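\documentclass[12pt,a4paper]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Sb}{\mathbb{S}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\sfe}{\mathsf{e}}
\newcommand{\sfr}{\mathsf{r}}
\newcommand{\sfc}{\mathsf{c}}
\newcommand{\sfd}{\mathsf{d}}
\newcommand{\sfu}{\mathsf{u}}
\newcommand{\res}{{\upharpoonright}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\non}{non}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\gs}{gs}
\DeclareMathOperator{\cost}{cost}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
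\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}[theorem]{Question}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title[On the meager ideal]{On the four cardinal characteristics of the meager ideal}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{03E17, 03E35, 03E40}
\keywords{Meager ideal, Cicho\'n's diagram, dominating system, generic measure}

\begin{document}

\begin{abstract}
Let $\M$ and $\N$ be the meager and the null ideal. We show that a dominating family equipped with suitable matrices of reals determines six entries of Cicho\'n's diagram. We add such a family by a ccc forcing defined from a generic product measure. This proves the consistency of $\add(\M)<\cov(\M)<\non(\M)<\cof(\M)$, and even of
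$\add(\N)<\bb<\cov(\M)<\non(\N)<\cov(\N)<\non(\M)<\dd<\cof(\N)$.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the possible orderings of the cardinal characteristics of the meager ideal. An ideal $\I$ on the reals has four such characteristics:
\begin{itemize}
\item $\add(\I)$, the least size of a subfamily of $\I$ whose union is not in $\I$;
\item $\cov(\I)$, the least size of a subfamily of $\I$ that covers the reals;
\item $\non(\I)$, the least size of a set of reals that is not in $\I$;
\item $\cof(\I)$, the least size of a base of $\I$.
\end{itemize}
Those of the meager ideal $\M$ and the null ideal $\N$ form Cicho\'n's diagram, together with the bounding number $\bb$ and the dominating number $\dd$. ZFC proves the following (see \cite{BJ}).
\begin{itemize}
\item[(Z1)] $\add(\M)=\min\{\bb,\cov(\M)\}$ and $\cof(\M)=\max\{\dd,\non(\M)\}$.
\item[(Z2)] $\cov(\M)\le\min\{\dd,\non(\N)\}$ and $\max\{\bb,\cov(\N)\}\le\non(\M)$.
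\item[(Z3)] $\add(\N)\le\add(\M)$, $\bb\le\dd$ and $\cof(\M)\le\cof(\N)$.
\end{itemize}
By (Z1), only eight entries of the diagram are independent. Each of the following is known to be consistent.
\begin{itemize}
\item[(C1)] (Goldstern, Kellner and Shelah \cite{GKS}; without large cardinals in \cite{GKMS}) Cicho\'n's maximum: the eight entries, $\aleph_1$ and $\cc$ are pairwise different. In these models $\non(\M)<\cov(\M)$.
\item[(C2)] (\cite{GKS}; without large cardinals by Brendle, Cardona and Mej\'ia \cite{BCM1}) $\add(\M)<\non(\M)<\cov(\M)<\cof(\M)$.
\item[(C3)] (Fischer, Goldstern, Kellner and Shelah \cite{FGKS}) $\cov(\M)=\dd=\aleph_1$, while $\aleph_1$, $\non(\M)$, $\non(\N)$, $\cof(\N)$ and $\cc$ are pairwise different.
\item[(C4)] (Brendle \cite{Br}) $\aleph_1<\cov(\M)=\non(\N)<\cov(\N)=\non(\M)$.
\end{itemize}
Much less is known when $\cov(\M)<\non(\M)$ than in the opposite case. The reason is that a finite support iteration of non-trivial ccc posets, of length of uncountable cofinality, forces $\non(\M)\le\cov(\M)$ because of the Cohen reals added at limit stages.

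We borrow the indexing by product orders from Cardona's notion of \emph{dominating system} \cite{Car}, which refines a construction of Yorioka \cite{Yo} and was designed to compute the cofinality of the strong measure zero ideal. There, each member of a dominating family carries a matrix of dense $G_\delta$ sets indexed by a product order $\kappa\times\lambda$. Each entry comes from a real that is generic over the part of the extension lying below its index.

We use a structure of similar shape for the meager ideal. In a \emph{dominating array} (Definition~\ref{def:array}), each member $d_t$ of a dominating family carries a matrix of dense $G_\delta$ sets, which cover the reals of smaller rank. We do not ask the matrices to be increasing or cofinal in an ideal. Instead, their index sets also label eventually different reals and random reals. Throughout, we consider cardinals such that
\begin{equation}\tag{$*$}\label{hyp}
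\begin{gathered}
\theta\le\mu\text{ and }\kappa\le\kappa'\le\lambda'\le\lambda\text{ are regular and uncountable,}\\
\theta\le\lambda'\text{ and }\kappa'\le\mu.
\end{gathered}
\end{equation}

\begin{mainthm}[Theorem~\ref{thm:array}]\label{thmA}
Assume \eqref{hyp}. If there is a dominating array on $(\kappa\times\lambda,\ \kappa'\times\lambda',\ \theta\times\mu)$, then
\[\bb=\theta,\quad\cov(\M)=\kappa,\quad\non(\N)=\kappa',\quad\cov(\N)=\lambda',\quad\non(\M)=\lambda,\quad\dd=\mu.\]
\end{mainthm}

There are two orders in which the characteristics of $\M$ could be pairwise different, and (C2) realizes one of them. This leaves the first of the following questions, which the second strengthens.
\begin{itemize}
\item[(Q1)] Is $\add(\M)<\cov(\M)<\non(\M)<\cof(\M)$ consistent?
\item[(Q2)] Can this hold while all eight independent entries are pairwise different?
\end{itemize}
Brendle, Cardona and Mej\'ia record (Q1) as open in \cite[Section~1]{BCM2}. To our knowledge, (C4) is the closest earlier result. We answer both questions positively, without large cardinals.

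\begin{mainthm}[Theorem~\ref{thm:main}]\label{thmB}
Assume \eqref{hyp} and let $\chi=\chi^{\aleph_0}\ge\max\{\lambda,\mu\}$. Then some ccc poset forces the conclusion of Theorem~\ref{thmA}, together with $\add(\N)=\aleph_1$ and $\cof(\N)=\cc=\chi$. In particular, it is consistent with ZFC that
\begin{multline*}
\add(\N)<\add(\M)=\bb<\cov(\M)<\non(\N)\\
<\cov(\N)<\non(\M)<\dd=\cof(\M)<\cof(\N).
\end{multline*}
\end{mainthm}

This gives eight values rather than the ten of (C1), since we separate neither $\add(\N)$ from $\aleph_1$ nor $\cof(\N)$ from $\cc$. The proof has three steps.
\begin{itemize}
\item[(P1)] An auxiliary poset $\PP$ adds a probability measure on the space of all candidates for the array. The measure is a product of finite distributions, in which some coordinates are hard to guess from others.
\item[(P2)] The final model is not an extension by $\PP$. We force with the ground model Baire sets, modulo those that $\PP$ forces to be null. This algebra is ccc because a finite factor of the generic measure can be exchanged for a uniform distribution.
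\item[(P3)] Density arguments in $\PP$ show that each requirement on the array holds with probability one.
\end{itemize}
The idea of adding Cohen reals over parts of a model, while other reals stay random over those parts, is that of Brendle's shattered iterations \cite{Br}. We do not use his amalgamated limits. The dominating family is added as in Hechler's theorem \cite{He}.

Section~\ref{sec:pre} collects the standard facts we need. Section~\ref{sec:array} introduces dominating arrays and proves Theorem~\ref{thmA}. Section~\ref{sec:model} proves Theorem~\ref{thmB}, and Section~\ref{sec:open} lists what remains open.

\section{Preliminaries}\label{sec:pre}

For $a,b\in\omega^\omega$, we write $a\le^*b$ if $a(n)\le b(n)$ for all but finitely many $n$, and $a\neq^*b$ if $a(n)\ne b(n)$ for all but finitely many $n$. The negation of $a\ne^*b$ is written $a=^\infty b$. A \emph{slalom} is a sequence $\varphi$ of subsets of $\omega$ with $|\varphi(n)|\le n+1$. It \emph{localizes} $a$ if $a(n)\in\varphi(n)$ for all but finitely many $n$.

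\begin{fact}[Bartoszy\'nski, Miller; see {\cite[Sections 2.3 and 2.4]{BJ}}]\label{fact:char}\
\begin{itemize}
\item[(a)] $\cov(\M)$ is the least size of an $F\subseteq\omega^\omega$ such that $\forall a\,\exists b\in F\,(a\ne^*b)$.
\item[(b)] $\non(\M)$ is the least size of an $F\subseteq\omega^\omega$ such that $\forall a\,\exists b\in F\,(a=^\infty b)$.
\item[(c)] $\add(\N)$ is the least size of a subset of $\omega^\omega$ that no single slalom localizes, and $\cof(\N)$ is the least number of slaloms needed to localize all of $\omega^\omega$.
\end{itemize}
\end{fact}

Let $\langle C_{n,k}:k<\omega\rangle$ list the clopen subsets of $2^\omega$ of measure at most $2^{-n}$. For $a\in\omega^\omega$ put $N_a:=\bigcap_m\bigcup_{n\ge m}C_{n,a(n)}$. These sets form a base of $\N$. For $r\in2^\omega$, let $\hat r(n)<2^n$ be the number whose binary digits are $r\res n$. By the Borel--Cantelli lemma, $\{r\in2^\omega:\hat r=^\infty c\}$ is null for each $c\in\omega^\omega$.

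Products of orders are ordered coordinatewise, and least elements are denoted by $0$. The following is immediate.

\begin{fact}\label{fact:prod}
Let $\kappa\le\lambda$ be infinite regular cardinals and $B\subseteq\kappa\times\lambda$.
\begin{itemize}
\item[(a)] If $|B|<\kappa$, then some $x\in\kappa\times\lambda$ satisfies $x>b$ for all $b\in B$.
\item[(b)] If $|B|<\lambda$, then some $x\in\kappa\times\lambda$ satisfies $x\not\le b$ for all $b\in B$.
\item[(c)] For each $b\in\kappa\times\lambda$ there is some $x\in\kappa\times\{0\}$ with $x\not\le b$.
\end{itemize}
\end{fact}

A \emph{Baire set} in a power $\Omega=\omega^J$ is a member of the product $\sigma$-algebra, and a \emph{Baire function} is a function measurable for this $\sigma$-algebra. Both depend on countably many coordinates, so they have Borel codes, through which we reinterpret them in extensions. We use the usual absoluteness of inclusion between coded sets, and of the measure of a coded set given the measures of the cylinders. The next fact is standard.

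\begin{fact}\label{fact:quot}
Let $\I$ be a proper $\sigma$-ideal of Baire subsets of $\Omega$ whose quotient algebra $\Sb$ is ccc. Then $\Sb$ adds a point $z\in\Omega$ that avoids every member of $\I$. Each $a\in\omega^\omega$ of the extension equals $f(z)$ for some ground model Baire function $f$.
\end{fact}
\begin{proof}
For a generic filter $H$, let $z(j)=k$ iff the class of $\{v\in\Omega:v(j)=k\}$ is in $H$. By induction on codes, $z\in E$ iff the class of $E$ is in $H$. The algebra $\Sb$ is complete. So, given a name $\dot a$ and $n<\omega$, we can partition $\Omega$ into Baire sets $E_{n,k}$ representing the Boolean values of ``$\dot a(n)=k$''. Let $f(v)(n)=k$ iff $v\in E_{n,k}$.
\end{proof}

For random variables $Y,Z$ with finitely many values, the \emph{guessing probability} of $Y$ from $Z$ is
\[\gs(Y\mid Z):=\max_F\Pr(Y=F(Z)),\]
where $F$ ranges over all functions. Item (c) below is the chain rule for min-entropy, as in \cite{DORS}.

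\begin{lemma}\label{lem:guess}\
\begin{itemize}
\item[(a)] If $Z'$ is a function of $Z$, then $\gs(Y\mid Z')\le\gs(Y\mid Z)$.
\item[(b)] If $W$ is any random element independent of $(Y,Z)$, then $\Pr(Y=F(Z,W))\le\gs(Y\mid Z)$ for every measurable $F$.
\item[(c)] If $W$ takes at most $L$ values, then $\gs(Y\mid Z,W)\le L\cdot\gs(Y\mid Z)$.
\end{itemize}
\end{lemma}
\begin{proof}
Item (a) is clear, and (b) follows from Fubini's theorem by fixing the value of $W$. For (c), note that $\Pr(Y=F(Z,W))\le\sum_w\Pr(Y=F(Z,w))$, where $w$ ranges over the values of $W$.
\end{proof}

\section{A connection between dominating arrays and Cicho\'n's diagram}\label{sec:array}

This section proves Theorem~\ref{thmA}.

\begin{definition}\label{def:array}
Let $S,R,T$ be directed partial orders with least elements. A \emph{dominating array on $(S,R,T)$} consists of a map $a\mapsto(x_a,y_a,t_a)$ from $\omega^\omega$ into $S\times R\times T$, and of reals $e_x,d_t,c_{x,y,t}\in\omega^\omega$ and $r_y\in2^\omega$ for $(x,y,t)\in S\times R\times T$. For all $a\in\omega^\omega$ and all $x,y,t$ we require:
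\begin{itemize}
\item[(I)] if $x\not\le x_a$, then $e_x\ne^*a$;
\item[(II)] if $y\not\le y_a$, then $r_y\notin N_a$;
\item[(III)] if $t>t_a$, then $a\le^*d_t$;
\item[(IV)] if $t\not\le t_a$, then $c_{x,y,t}\not\le^*a$;
\item[(V)] if $t\not\le t_a$, $y\ge y_a$ and $x\ge x_a$, then $c_{x,y,t}=^\infty a$;
\item[(VI)] if $t\not\le t_a$, $y\ge y_a$ and $a(n)<2^n$ for all $n$, then $c_{x,y,t}=^\infty a$.
\end{itemize}
\end{definition}

The matrix attached to $d_t$ consists of the dense $G_\delta$ sets $\{a:a=^\infty c_{x,y,t}\}$ for $(x,y)\in S\times R$. Clause (VI) puts no demand on $x$. This is what separates the characteristics of $\N$ from those of $\M$.

\begin{theorem}\label{thm:array}
Assume \eqref{hyp}, and let $S=\kappa\times\lambda$, $R=\kappa'\times\lambda'$ and $T=\theta\times\mu$. If there is a dominating array on $(S,R,T)$, then
\[\bb=\theta,\quad\cov(\M)=\kappa,\quad\non(\N)=\kappa',\quad\cov(\N)=\lambda',\quad\non(\M)=\lambda,\quad\dd=\mu.\]
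\end{theorem}
\begin{proof}
Below, (a)--(c) refer to Fact~\ref{fact:prod}.

\emph{The values of $\bb$ and $\dd$.} By (a) and (III), any fewer than $\theta$ reals are dominated by a single $d_t$. Hence $\bb\ge\theta$ and $\dd\le|T|=\mu$. By (c) and (IV), the family $\{c_{0,0,t}:t\in\theta\times\{0\}\}$ is unbounded, so $\bb\le\theta$. By (b) and (IV), no family of size less than $\mu$ is dominating.

\emph{The meager ideal.} We use Fact~\ref{fact:char}. By (c) and (I), each real is eventually different from some $e_x$ with $x\in\kappa\times\{0\}$, so $\cov(\M)\le\kappa$. By (b) and (I), any fewer than $\lambda$ reals are eventually different from a single $e_x$, so $\non(\M)\ge\lambda$.

Let $F\subseteq\omega^\omega$ have size less than $\kappa$. Since $\kappa\le\kappa'\le\mu$, we can apply (a) in $S$ and $R$, and (b) in $T$. Then (V) gives a single $c_{x,y,t}$ that is infinitely often equal to each member of $F$. Hence $\cov(\M)\ge\kappa$. By (c) and (V), each real is infinitely often equal to some $c_{x,y,t}$ with $t\in\theta\times\{0\}$. Hence $\non(\M)\le\lambda\cdot\lambda'\cdot\theta=\lambda$.

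\emph{The null ideal.} By (c) and (II), the set $\{r_y:y\in\kappa'\times\{0\}\}$ is not null. By (b) and (II), fewer than $\lambda'$ null sets cannot cover $2^\omega$. So $\non(\N)\le\kappa'$ and $\cov(\N)\ge\lambda'$.

Now consider the null sets $A^t_y:=\{r\in2^\omega:\hat r=^\infty c_{0,y,t}\}$. By (VI), using (a) in $R$ and (b) in $T$, each subset of $2^\omega$ of size less than $\kappa'$ lies in a single $A^t_y$. By (VI) and (c), the sets $A^t_y$ with $t\in\theta\times\{0\}$ cover $2^\omega$. So $\non(\N)\ge\kappa'$ and $\cov(\N)\le\lambda'\cdot\theta=\lambda'$.
\end{proof}

\section{Model for the cardinal characteristics of the meager ideal}\label{sec:model}

This section proves Theorem~\ref{thmB}. Fix an infinite cardinal $\chi=\chi^{\aleph_0}$ and partial orders $S,R,T$ of size at most $\chi$. We assume that they have least elements, that their countable subsets are bounded, and that $T$ is well-founded.

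\subsection*{Blocks}
We use the following pairwise distinct \emph{indices}, where $x\in S$, $y\in R$, $t\in T$ and $\xi<\chi$. Each has a \emph{rank} in $S\times R\times T$:
\[
\begin{array}{c|ccccc}
\text{index}&\sfe_x&\sfr_y&\sfc_{x,y,t}&\sfu_\xi&\sfd_t\\ \hline
\text{rank}&(x,0,0)&(0,y,0)&(x,y,t)&(0,0,0)&(0,0,t)
\end{array}
\]
The components of the rank are called the $S$-rank, the $R$-rank and the $T$-rank. Let $I^+$ be the set of all indices, $I:=I^+\smallsetminus\{\sfd_t:t\in T\}$, and $\Omega:=\omega^{I^+\times\omega}$. We identify an index $i$ with the projection $z\mapsto z(i,\cdot)$ from $\Omega$ to $\omega^\omega$. A \emph{position} is a pair $(i,n)\in I\times\omega$. We say that it \emph{belongs to} $i$, and give it the rank of $i$.

A \emph{block} is a finitely supported probability measure $\rho$ on $\omega^D$, where $D=\dom\rho$ is a finite, possibly empty, set of positions. The product of two blocks with disjoint domains is written $\rho\otimes\rho'$.

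\begin{definition}
Let $X\subseteq I$ be finite, let $\rho$ be a block with domain $D$, and let $v\in\omega^D$ be distributed according to $\rho$. For $x\in S$ let $D^x$ be the set of positions in $D$ whose $S$-rank is not $\ge x$. For $y\in R$ let $D_y$ be the set of those whose $R$-rank is not $\ge y$.
\begin{itemize}
\item[(1)] The block $\rho$ is \emph{$X$-fair} if, for each $\sfr_y\in X$, the values of $v$ at the positions belonging to $\sfr_y$ are independent fair bits, and are jointly independent of $v\res D_y$.
\item[(2)] The \emph{$X$-cost} of $\rho$ is
\[\cost_X(\rho):=\sum_{\sfe_x\in X}\ \sum_{n:\,(\sfe_x,n)\in D}\gs\bigl(v(\sfe_x,n)\mid v\res D^x\bigr).\]
\end{itemize}
\end{definition}

Products and marginals of $X$-fair blocks are $X$-fair. By Lemma~\ref{lem:guess}(a),(b), passing to a marginal does not increase the cost, and
\[\cost_X(\rho\otimes\rho')=\cost_X(\rho)+\cost_X(\rho').\]
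If no position of $\rho$ belongs to a member of $X$, then $\rho$ is $X$-fair and has cost $0$.

\subsection*{The generic measure}
Let $A\subseteq T$ be downward closed. Write $I_A$ for the set of members of $I$ with $T$-rank in $A$, and $\rho\res A$ for the marginal of a block $\rho$ on its positions in $I_A\times\omega$. In subscripts and restrictions, ``${<}t$'' stands for $\{t'\in T:t'<t\}$.

We use Hechler forcing in the form $\omega^{<\omega}\times\omega^\omega$. Here $(s',f')\le(s,f)$ iff $s'\supseteq s$, $f'\ge f$ pointwise, and $s'(n)\ge f(n)$ whenever $|s|\le n<|s'|$. We call $s$ the \emph{stem}.

\begin{definition}\label{def:P}
We define $\PP_{<t}$ by recursion on $t\in T$, and then $\PP_A$ for all downward closed $A$, by the same clauses. A condition in $\PP_A$ is a tuple $p=(\sigma^p,X^p,\eps^p,h^p)$ such that:
\begin{itemize}
\item $\sigma^p$ is a block with domain contained in $I_A\times\omega$;
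\item $X^p\subseteq I_A$ is finite and $0<\eps^p\le1$;
\item $h^p$ is a finite partial function on $A$, and each $h^p(t)$ is a pair $(s,\dot f)$, where $s\in\omega^{<\omega}$ and $\dot f$ is a nice $\PP_{<t}$-name for a member of $\omega^\omega$.
\end{itemize}
For downward closed $B\subseteq A$, put $p\res B:=(\sigma^p\res B,\ X^p\cap I_B,\ \eps^p,\ h^p\res B)$. Let $q\le p$ iff:
\begin{itemize}
\item[(a)] $X^q\supseteq X^p$, and $\sigma^q=\sigma^p\otimes\rho$ for some $X^p$-fair block $\rho$ with $\cost_{X^p}(\rho)+\eps^q\le\eps^p$;
\item[(b)] $\dom h^q\supseteq\dom h^p$, and for each $t\in\dom h^p$ the condition $q\res{<}t$ forces $h^q(t)\le h^p(t)$ in Hechler forcing.
\end{itemize}
Finally, $\PP:=\PP_T$.
\end{definition}

By induction and the remarks on blocks, restrictions preserve $\le$, and $\le$ is a preorder. We make no claim that $\PP$ preserves cardinals.

\begin{lemma}\label{lem:lift}
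Let $p\in\PP$ and let $q\le p\res A$ in $\PP_A$, say $\sigma^q=(\sigma^p\res A)\otimes\rho$. Let $\rho'$ be an $X^p$-fair block, with domain disjoint from $\dom\sigma^p$, such that
\[\rho'\res A=\rho\quad\text{and}\quad\cost_{X^p}(\rho')+\eps^q\le\eps^p.\]
Then there is some $p'\le p$ with $p'\res A=q$ and $\sigma^{p'}=\sigma^p\otimes\rho'$. The choice $\rho'=\rho$ is always allowed.
\end{lemma}
\begin{proof}
Put $p':=(\sigma^p\otimes\rho',\ X^p\cup X^q,\ \eps^q,\ h^q\cup h^p\res(T\smallsetminus A))$. Then $p'\res A=q$, and clause (a) holds by assumption. Clause (b) holds for $t\in A$ because $p'\res{<}t=q\res{<}t$, and it is trivial for $t\notin A$. The last sentence holds because no position of $\rho$ belongs to a member of $X^p\smallsetminus I_A$.
\end{proof}

So $p\mapsto p\res A$ is a projection. If $G$ is $\PP$-generic over $V$, the restrictions of its members therefore generate a $\PP_A$-generic filter $G_A$.

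Any index in $I$ can be added to $X^p$. Any position can be added to $\dom\sigma^p$: halve $\eps^p$ and multiply $\sigma^p$ by a block on that position alone. This block is a fair bit if the position belongs to some $\sfr_y$, and is uniform on at least $2/\eps^p$ values otherwise.

Likewise, any $t$ can be added to $\dom h^p$, and the name in $h^p(t)$ can be increased above any given $\PP_{<t}$-name for a real. To lengthen the stem, decide the next value of the name in $\PP_{<t}$ and apply Lemma~\ref{lem:lift}. So the union $d^G_t$ of the stems at $t$ dominates $\omega^\omega\cap V[G_{<t}]$.

By Kolmogorov's theorem, in $V[G]$ there is a unique probability measure $m_G$ on the Baire subsets of $\Omega$ such that
\begin{itemize}
\item each $\sigma^p$ with $p\in G$ is a marginal of $m_G$, and
\item for each $t$, $\sfd_t=d^G_t$ almost surely.
\end{itemize}
By clause (a) of the order, for every $p\in G$ we have
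\begin{equation}\label{eq:factor}
m_G=\sigma^p\otimes m',
\end{equation}
where $m'$ is the marginal of $m_G$ on the complement of $\dom\sigma^p$.

In the same way, $G_A$ defines in $V[G_A]$ a measure $m_{G_A}$ on the coordinates of $T$-rank in $A$. It agrees with $m_G$ on cylinders in these coordinates. Hence the two measures agree on all Baire sets that are coded in $V[G_A]$ and depend only on these coordinates. We write $\dot m$ for the name of either measure.

\begin{definition}
In $V$, let $\I$ be the family of Baire sets $E\subseteq\Omega$ such that $\Vdash_\PP\dot m(E)=0$. This is a proper $\sigma$-ideal. Let $\Sb$ be the algebra of Baire sets modulo $\I$.
\end{definition}

\subsection*{The chain condition}
The order below a condition $p$ depends on $\sigma^p$ only through its domain. So the first factor in \eqref{eq:factor} can be exchanged without losing genericity.

\begin{lemma}\label{lem:swap}
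Let $p=(\sigma,X,\eps,h)\in\PP$ and let $\tau$ be a block with $\dom\tau=\dom\sigma$. Then there is a condition $p^*=(\tau,X,\eps,h^*)$, where $h^*$ has the same domain and stems as $h$, with the following property. If $G^*\ni p^*$ is generic and $m_{G^*}=\tau\otimes m'$, then there is a generic $G\ni p$ with $V[G]=V[G^*]$ and $m_G=\sigma\otimes m'$.
\end{lemma}
\begin{proof}
We identify two conditions when each extends the other. Let $\CC_A$ and $\CC^*_A$ be the parts of $\PP_A$ below $(\sigma,X,\eps,\emptyset)\res A$ and $(\tau,X,\eps,\emptyset)\res A$, respectively. We define isomorphisms $\Phi_A\colon\CC_A\to\CC^*_A$ that commute with restrictions, first for the sets ${<}t$ by recursion on $t$, and then for $A=T$. Put
\[\Phi_A\bigl((\sigma\res A)\otimes\rho,\ Y,\ \eta,\ g\bigr):=\bigl((\tau\res A)\otimes\rho,\ Y,\ \eta,\ g^*\bigr).\]
Here $g^*(t)=(s,\dot f^*)$ whenever $g(t)=(s,\dot f)$, where $\dot f^*$ is the translation of $\dot f$ by $\Phi_{<t}$. This makes sense because, below the top of $\CC_{<t}$, every $\PP_{<t}$-name for a real is equivalent to a $\CC_{<t}$-name and conversely. The same holds for $\CC^*_{<t}$.

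These maps commute with restrictions. For two conditions in $\CC_A$, clause (a) of Definition~\ref{def:P} involves only their components $\rho,Y,\eta$, so it is preserved in both directions. Clause (b) is preserved in both directions by the induction hypothesis. Exchanging the roles of $\sigma$ and $\tau$ gives the inverse map.

Let $p^*:=\Phi_T(p)$, and let $G$ be generated by $\Phi_T^{-1}[G^*\cap\CC^*_T]$. Corresponding conditions have the same block $\rho$ and the same stems. So $m_G$ and $m_{G^*}$ have the same marginal on the complement of $\dom\sigma$.
\end{proof}

\begin{lemma}\label{lem:ccc}
$\Sb$ is ccc.
\end{lemma}
\begin{proof}
Let $E_\alpha\notin\I$ be Baire sets for $\alpha<\omega_1$. Choose conditions $p_\alpha=(\sigma_\alpha,X_\alpha,\eps_\alpha,h_\alpha)$ and rationals $\delta_\alpha>0$ such that $p_\alpha\Vdash\dot m(E_\alpha)>\delta_\alpha$. Put $D(\alpha):=\dom\sigma_\alpha$. Let $J_\alpha\subseteq I^+$ be the finite set consisting of the members of $X_\alpha$, the indices with a position in $D(\alpha)$, and the $\sfd_t$ with $t\in\dom h_\alpha$.

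After passing to an uncountable subfamily and renumbering it, we may assume:
\begin{itemize}
\item the sets $J_\alpha$ form a $\Delta$-system with root $J$;
\item the set $D(\alpha)\cap(J\times\omega)$ does not depend on $\alpha$, nor does the stem of $h_\alpha(t)$ for $\sfd_t\in J$;
\item there are $\delta>0$ and $k,M<\omega$, with $M\ge1$, such that for all $\alpha$ we have $\delta_\alpha=\delta$, $|D(\alpha)|=k$, and $\sigma_\alpha$ concentrates on $M^{D(\alpha)}$.
\end{itemize}
Fix a natural number $N>M^k/\delta$. From now on $\alpha$ ranges below $N$. Put
\[D:=\bigcup_{\alpha<N}D(\alpha),\qquad X:=\bigcup_{\alpha<N}X_\alpha,\qquad\eps:=\min_{\alpha<N}\eps_\alpha.\]
Let $\tau$ and $\tau_\alpha$ be the uniform distributions on $M^D$ and $M^{D\smallsetminus D(\alpha)}$, respectively. No position in $D\smallsetminus D(\alpha)$ belongs to a member of $J_\alpha$. So $\tau_\alpha$ is $X_\alpha$-fair with $X_\alpha$-cost $0$, and
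\[q_\alpha:=(\sigma_\alpha\otimes\tau_\alpha,\ X,\ \eps,\ h_\alpha)\le p_\alpha.\]
Moreover, with a constant that does not depend on $N$,
\begin{equation}\label{eq:dom}
\sigma_\alpha\otimes\tau_\alpha\le M^k\cdot\tau.
\end{equation}

Apply Lemma~\ref{lem:swap} to $q_\alpha$ and $\tau$ to get $q^*_\alpha=(\tau,X,\eps,h^*_\alpha)$. These $N$ conditions have the same first three components, and their stems agree at common coordinates. So they have a common extension, obtained by taking at each $t$ a name for the pointwise maximum of the names occurring there.

Let $G^*$ be a generic filter containing this extension, and write $m_{G^*}=\tau\otimes m'$. For each $\alpha<N$, Lemma~\ref{lem:swap} gives a generic $G^\alpha\ni q_\alpha$ with $m_{G^\alpha}=\sigma_\alpha\otimes\tau_\alpha\otimes m'$. By \eqref{eq:dom},
\[m_{G^*}(E_\alpha)\ge M^{-k}\,m_{G^\alpha}(E_\alpha)>M^{-k}\delta>1/N.\]
Hence $m_{G^*}(E_\alpha\cap E_\beta)>0$ for some $\alpha<\beta<N$. So $E_\alpha\cap E_\beta\notin\I$, and the given family is not an antichain.
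\end{proof}

\subsection*{The generic array}
For the next two lemmas, fix in $V$ a Baire function $f\colon\Omega\to\omega^\omega$ that depends only on indices of rank $\le(x_0,y_0,t_0)$. We treat $f$ and the indices as random variables on $\Omega$. ``Almost surely'' means with $m_G$-probability one for every generic $G$, that is, outside a set in $\I$. Let $\bar\sfr_y\in2^\omega$ be $\sfr_y$ reduced modulo $2$.

\begin{lemma}\label{lem:easy}
Each of the following holds almost surely.
\begin{itemize}
\item[(i)] $\sfe_x\ne^*f$, provided $x\not\le x_0$.
\item[(ii)] $\bar\sfr_y\notin N_f$, provided $y\not\le y_0$.
\item[(iii)] $f\le^*\sfd_t$, provided $t>t_0$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $G$ be generic.

(i) The function $f$ depends only on indices whose $S$-rank is not $\ge x$. Choose $p\in G$ with $\sfe_x\in X^p$. Let $q\le p$ be in $G$, with $\sigma^q=\sigma^p\otimes\rho$ and $D=\dom\rho$. By \eqref{eq:factor}, the values on $D$ are independent of all the remaining values. Within $D$, the function $f$ depends only on $D^x$. So Lemma~\ref{lem:guess}(b) gives
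\[\sum_{n:\,(\sfe_x,n)\in D}m_G\bigl(\sfe_x(n)=f(n)\bigr)\le\cost_{X^p}(\rho)\le1.\]
As $q$ varies, $D$ exhausts the positions outside $\dom\sigma^p$. Hence $\sum_nm_G(\sfe_x(n)=f(n))$ is finite, and the Borel--Cantelli lemma applies.

(ii) Choose $p\in G$ with $\sfr_y\in X^p$, and $n_0$ such that $(\sfr_y,n)\notin\dom\sigma^p$ for all $n\ge n_0$. By fairness and \eqref{eq:factor}, $\langle\sfr_y(n):n\ge n_0\rangle$ is a sequence of independent fair bits. For the same reason it is independent of the family of all indices whose $R$-rank is not $\ge y$, and hence of $f$. For each $a$, the closure of $N_a$ under finite modifications is null, and membership in it does not depend on the first $n_0$ bits. Now apply Fubini's theorem.

(iii) The function $f$ depends only on indices of $T$-rank ${<}t$. In $V[G_{<t}]$ choose $g\in\omega^\omega$ such that $m_{G_{<t}}(f(n)>g(n))\le2^{-n}$ for all $n$. The same bounds hold for $m_G$, so $f\le^*g$ with probability one. Finally, $g\le^*d^G_t$.
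\end{proof}

\begin{lemma}\label{lem:hit}
Let $\sfc=\sfc_{x,y,t}$, where $t\not\le t_0$.
\begin{itemize}
\item[(i)] Almost surely $\sfc\not\le^*f$.
\item[(ii)] Assume $y\ge y_0$. Assume also that either $x\ge x_0$, or $f(z)(n)<2^n$ for all $z$ and $n$. Then almost surely $\sfc=^\infty f$.
\end{itemize}
\end{lemma}
\begin{proof}
Put $A:=\{t'\in T:t'\le t_0\}$, so $\sfc\notin I_A$. Fix $p\in\PP$, $n_0<\omega$ and $\delta>0$. By density, it is enough to find $p'\le p$ forcing that, with probability greater than $1-\delta$, some $n\ge n_0$ satisfies $\sfc(n)>f(n)$ in case (i), or $\sfc(n)=f(n)$ in case (ii).

(i) Choose $n\ge n_0$ with $(\sfc,n)\notin\dom\sigma^p$. In $\PP_A$ find $q\le p\res A$ and $k<\omega$ such that $q\Vdash\dot m(f(n)\ge k)<\delta$. Write $\sigma^q=(\sigma^p\res A)\otimes\rho$. Let $\rho'$ be the product of $\rho$ with the point mass that gives $(\sfc,n)$ the value $k$. Lemma~\ref{lem:lift} yields the required $p'$.

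(ii) A new block must be independent of $\sigma^p$, so we make one guess for each possible outcome of $\sigma^p$. Let $K$ be the finite support of $\sigma^p$. For $w\in K$ choose distinct numbers $n_w\ge n_0$ with $(\sfc,n_w)\notin\dom\sigma^p$. Put $L:=\prod_{w\in K}2^{n_w}$, and let $p_1\le p$ be obtained by replacing $\eps^p$ with $\eps^p/L$.

In an extension by $\PP_A$, each $\sfd_{t'}$ with $t'\in A$ is constant with probability one. So each $f(n_w)$ agrees, outside a set of arbitrarily small measure, with a function of finitely many positions of rank $\le(x_0,y_0,t_0)$. Since blocks have finite support, this function can be taken from $V$.

We can therefore find a condition $q\le p_1\res A$ in $\PP_A$, a set $D\subseteq\dom\sigma^q$ of positions of rank $\le(x_0,y_0,t_0)$, and functions $F_w\colon\omega^D\to\omega$, such that
\begin{equation}\label{eq:approx}
q\Vdash\dot m\bigl(\{z:\exists w\in K\ \ f(z)(n_w)\ne F_w(z\res D)\}\bigr)<\delta.
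\end{equation}
If $f$ is bounded as in the second alternative, we also arrange that $F_w<2^{n_w}$.

Write $\sigma^q=(\sigma^p\res A)\otimes\rho$. Define a block $\rho'$ on $\dom\rho\cup\{(\sfc,n_w):w\in K\}$ as follows. Draw $v$ according to $\rho$, and give each position $(\sfc,n_w)$ the value $F_w((w\cup v)\res D)$. Then $\rho'\res A=\rho$. Let $W$ be the tuple of the new values. It is a function of the values of $v$ at positions of rank $\le(x_0,y_0,t_0)$.

\emph{The block $\rho'$ is $X^p$-fair.} Let $\sfr_{y'}\in X^p$. If $y\ge y'$, the new positions play no role in the requirement for $\sfr_{y'}$. If $y\not\ge y'$, then $y_0\not\ge y'$. So $W$ is a function of $v\res(\dom\rho)_{y'}$, and the required independence is inherited from $\rho$.

\emph{We have $\cost_{X^p}(\rho')\le L\cdot\cost_{X^p}(\rho)$.} If $f$ is bounded, then $W$ takes at most $L$ values, and Lemma~\ref{lem:guess}(c) applies to each summand. Suppose instead that $x\ge x_0$, and let $\sfe_{x'}\in X^p$. If $x\ge x'$, the new positions play no role in the summands for $\sfe_{x'}$. If $x\not\ge x'$, then $x_0\not\ge x'$, so $W$ is a function of $v\res(\dom\rho)^{x'}$. In both cases the summands are unchanged.

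As $q\le p_1\res A$, it follows that
\[\cost_{X^p}(\rho')+\eps^q\le L\bigl(\cost_{X^p}(\rho)+\eps^q\bigr)\le\eps^p.\]
So Lemma~\ref{lem:lift} gives $p'\le p$ with $p'\res A=q$ and $\sigma^{p'}=\sigma^p\otimes\rho'$.

Let $G\ni p'$ be generic. For $m_G$-almost every $z$, the outcome $w:=z\res\dom\sigma^p$ lies in $K$, and $z(\sfc,n_w)=F_w(z\res D)$ for this $w$. By \eqref{eq:approx}, this value equals $f(z)(n_w)$ with probability greater than $1-\delta$.
\end{proof}

The indices $\sfu_\xi$ take care of $\add(\N)$ and $\cof(\N)$.

\begin{lemma}\label{lem:noise}
Let $\varphi\in V$ be a Baire function from $\Omega$ into the slaloms that does not depend on $\sfu_\xi$. Then almost surely $\varphi$ does not localize $\sfu_\xi$.
\end{lemma}
\begin{proof}
Fix $p\in\PP$, $n_0<\omega$ and $\delta>0$. Choose $n\ge n_0$ with $(\sfu_\xi,n)\notin\dom\sigma^p$. Multiply $\sigma^p$ by a block on this position alone that is uniform on more than $(n+1)/\delta$ values. This block is $X^p$-fair and has cost $0$, so we obtain an extension of $p$. By \eqref{eq:factor}, it forces that $\sfu_\xi(n)$ is independent of $\varphi$. Hence it forces $\dot m(\sfu_\xi(n)\in\varphi(n))<\delta$. By density, for each $n_0$ the event ``$\sfu_\xi(n)\in\varphi(n)$ for all $n\ge n_0$'' is in $\I$.
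\end{proof}

We can now prove Theorem~\ref{thmB}.

\begin{theorem}\label{thm:main}
Assume \eqref{hyp} and let $\chi=\chi^{\aleph_0}\ge\max\{\lambda,\mu\}$. Then some ccc poset forces
\begin{gather*}
\add(\N)=\aleph_1,\quad\bb=\theta,\quad\cov(\M)=\kappa,\quad\non(\N)=\kappa',\\
\cov(\N)=\lambda',\quad\non(\M)=\lambda,\quad\dd=\mu,\quad\cof(\N)=\cc=\chi.
\end{gather*}
\end{theorem}
\begin{proof}
Construct $\Sb$ from $S=\kappa\times\lambda$, $R=\kappa'\times\lambda'$ and $T=\theta\times\mu$. By Lemma~\ref{lem:ccc} it is ccc, so \eqref{hyp} still holds in the extension. Let $z$ be the generic point given by Fact~\ref{fact:quot}.

\emph{Step 1: the array.} Put
\[e_x:=\sfe_x(z),\qquad r_y:=\bar\sfr_y(z),\qquad d_t:=\sfd_t(z),\qquad c_{x,y,t}:=\sfc_{x,y,t}(z).\]
For each $a\in\omega^\omega$ choose a Baire function $f\in V$ with $a=f(z)$. If $a(n)<2^n$ for all $n$, truncate $f$ so that it obeys the same bounds everywhere. The function $f$ depends on countably many indices. Let $(x_a,y_a,t_a)$ be an upper bound of their ranks.

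Since $z$ avoids every set in $\I$, Lemma~\ref{lem:easy} gives (I)--(III) of Definition~\ref{def:array}, and Lemma~\ref{lem:hit} gives (IV)--(VI). So we have a dominating array, and Theorem~\ref{thm:array} gives the six middle values.

\emph{Step 2: the remaining values.} Each slalom in the extension is $\varphi(z)$ for some slalom-valued Baire function $\varphi\in V$. By Lemma~\ref{lem:noise}, it localizes $\sfu_\xi(z)$ for only countably many $\xi<\chi$. By Fact~\ref{fact:char}(c), $\add(\N)=\aleph_1$ and $\cof(\N)\ge\chi$. Finally, $V$ has only $\chi^{\aleph_0}=\chi$ Baire functions from $\Omega$ into $\omega^\omega$, so $\cc\le\chi$.
\end{proof}

This answers (Q1) and (Q2).

\begin{corollary}\
\begin{itemize}
\item[(a)] For any regular uncountable $\theta\le\kappa\le\lambda\le\mu$, some ccc poset forces $\add(\M)=\theta$, $\cov(\M)=\kappa$, $\non(\M)=\lambda$ and $\cof(\M)=\mu$.
\item[(b)] If ZFC is consistent, then so is ZFC together with
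\begin{gather*}
\add(\N)=\aleph_1,\quad\add(\M)=\bb=\aleph_2,\quad\cov(\M)=\aleph_3,\quad\non(\N)=\aleph_4,\\
\cov(\N)=\aleph_5,\quad\non(\M)=\aleph_6,\quad\cof(\M)=\dd=\aleph_7,\quad\cof(\N)=\aleph_8.
\end{gather*}
\end{itemize}
\end{corollary}
\begin{proof}
Use Theorem~\ref{thm:main} and (Z1). For (a), take $\kappa'=\kappa$, $\lambda'=\lambda$ and $\chi=\mu^{\aleph_0}$. For (b), start from a model of GCH.
\end{proof}

\begin{remark}
The values in (a) can also be obtained with $\cov(\N)\le\add(\M)$ and $\cof(\M)\le\non(\N)$. Take $R=\{0\}$ in the construction. The computations of $\bb$, $\dd$, $\cov(\M)$ and $\non(\M)$ in Theorem~\ref{thm:array} still apply, since every subset of $R$ is bounded. The last paragraph of that proof now gives $\cov(\N)\le\theta$ and $\non(\N)\ge\mu$.
\end{remark}

\section{Open problems}\label{sec:open}

Our models satisfy $\add(\N)=\aleph_1$ and $\cof(\N)=\cc$, so we leave the following open.

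\begin{question}
Is Cicho\'n's maximum consistent with $\cov(\M)<\non(\M)$?
\end{question}

One might try to replace Hechler forcing by localization forcing in Definition~\ref{def:P}. However, the proof of Lemma~\ref{lem:ccc} amalgamates $N$ conditions, where $N$ is chosen after the stems are fixed. It does not apply to iterands that are only $\sigma$-linked.

Let $\E$ be the $\sigma$-ideal generated by the closed null sets. The next question appears beside (Q1) in \cite{BCM2}. Theorem~\ref{thm:main} does not answer it, because its models satisfy $\non(\E)\le\non(\N)\le\cov(\N)\le\cov(\E)$.

\begin{question}
Is $\add(\E)<\cov(\E)<\non(\E)<\cof(\E)$ consistent?
\end{question}

Finally, one can ask about other orderings of the eight entries. A natural case is the ordering of \cite{GKS} with its two central terms exchanged.

\begin{question}
Is it consistent that
\[\add(\N)<\cov(\N)<\bb<\cov(\M)<\non(\M)<\dd<\non(\N)<\cof(\N)\,?\]
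\end{question}

{\small
\begin{thebibliography}{GKMS22}

\bibitem[BJ95]{BJ} T.~Bartoszy\'nski and H.~Judah, \emph{Set Theory: On the Structure of the Real Line}, A K Peters, 1995.

\bibitem[Bre23]{Br} J.~Brendle, \emph{Shattered iterations}, preprint, 2023.

\bibitem[BCM21]{BCM1} J.~Brendle, M.~A. Cardona and D.~A. Mej\'ia, \emph{Filter-linkedness and its effect on preservation of cardinal characteristics}, Ann. Pure Appl. Logic 172 (2021).

\bibitem[BCM23]{BCM2} J.~Brendle, M.~A. Cardona and D.~A. Mej\'ia, \emph{Separating cardinal characteristics of the strong measure zero ideal}, arXiv:2309.01931.

\bibitem[Car20]{Car} M.~A. Cardona, \emph{On cardinal characteristics associated with the strong measure zero ideal}, arXiv:2003.07066.

\bibitem[DORS08]{DORS} Y.~Dodis, R.~Ostrovsky, L.~Reyzin and A.~Smith, \emph{Fuzzy extractors: how to generate strong keys from biometrics and other noisy data}, SIAM J. Comput. 38 (2008), 97--139.

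\bibitem[FGKS17]{FGKS} A.~Fischer, M.~Goldstern, J.~Kellner and S.~Shelah, \emph{Creature forcing and five cardinal characteristics in Cicho\'n's diagram}, Arch. Math. Logic 56 (2017), 1045--1103.

\bibitem[GKMS22]{GKMS} M.~Goldstern, J.~Kellner, D.~A. Mej\'ia and S.~Shelah, \emph{Cicho\'n's maximum without large cardinals}, J. Eur. Math. Soc. 24 (2022), 3951--3967.

\bibitem[GKS19]{GKS} M.~Goldstern, J.~Kellner and S.~Shelah, \emph{Cicho\'n's maximum}, Ann. of Math. 190 (2019), 113--143.

\bibitem[Hec74]{He} S.~H. Hechler, \emph{On the existence of certain cofinal subsets of ${}^\omega\omega$}, in: Axiomatic Set Theory, Proc. Sympos. Pure Math. 13, Part II, Amer. Math. Soc., 1974, 155--173.

\bibitem[Yor02]{Yo} T.~Yorioka, \emph{The cofinality of the strong measure zero ideal}, J. Symbolic Logic 67 (2002), 1373--1384.

\end{thebibliography}
}

\end{document}
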